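\documentclass{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{M\"obius orthogonality for functions of low rank in the digits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{M\"obius function, digital functions, twisted correlations, communication complexity, $S$-adic subshifts}

\begin{abstract}
Cut the base $q$ expansion of the integers below $N$ into two consecutive parts, each with a positive proportion of the digits, and arrange the values of the M\"obius function in the resulting matrix. We prove that this matrix has operator norm $o(\sqrt N)$ and is orthogonal to every bounded matrix of rank $(\log N)^{O(1)}$. Thus the M\"obius and Liouville functions are orthogonal to all functions of $\nu$ digits with communication complexity $O(\log\nu)$, and in particular to ordered branching programs of polynomial width. The method also proves Sarnak's conjecture for all $S$-adic subshifts of constant length on bounded alphabets, including all generalized Morse subshifts. The main step is an inverse theorem for correlations twisted by a carry.
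\end{abstract}
\maketitle

\section{Introduction}

The M\"obius function $\mu$ is expected to be orthogonal to every simple function of the digits. This expectation has been pursued along two lines. The dynamical line is Sarnak's conjecture \cite{Sar}. Here orthogonality is known for the Thue--Morse and Rudin--Shapiro sequences \cite{MR10,MR15}, for automatic and $q$-semimultiplicative sequences \cite{Mul,Kon}, and for several classes of generalized Morse sequences \cite{FKLM,Vee}. The computational line starts from Sarnak's question about functions computable in polynomial time, and from Kalai's proposal to study restricted models; see \cite{KKV}. It includes the theorems of Green on circuits of bounded depth \cite{Gre} and of Bourgain on Walsh functions \cite{Bou}, and recent work on other digital characters \cite{Poz}.

Many of these examples share a crude property. If $H$ is a power of $2$, the $\pm1$ Thue--Morse sequence satisfies
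\[
t(x+Hy)=t(x)t(y),\qquad 0\le x<H,\quad y\ge0,
\]
so it has rank one as a matrix in $(x,y)$. Walsh functions also have rank one, and automatic sequences have bounded rank. The proofs just cited rely on information about the factors, such as their Fourier coefficients. We address the question of whether low rank at \emph{one} place is enough, with nothing known about the factors. To our knowledge this was open even in rank one.

Throughout, $\ff$ denotes either $\mu$ or the Liouville function $\lambda$, and $\ff(0)=0$.

\begin{theorem}\label{matrix}
Fix $q\ge2$ and $\varepsilon>0$. Let $H$ be a power of $q$, let $N=HY$, and suppose $N^\varepsilon\le H\le N^{1-\varepsilon}$. As $N\to\infty$, the matrix
\[
\bigl(\ff(x+Hy)\bigr)_{0\le x<H,\ 0\le y<Y}
\]
has operator norm $o(\sqrt N)$. Moreover, $\sum_{y<Y}\ff(x+Hy)\ff(x'+Hy)=o(Y)$ for all but $o(H^2)$ pairs $0\le x,x'<H$.
\end{theorem}

The main theorem allows the rank to grow and the two parts of the expansion to overlap. Write $[N]=\{1,\dots,N\}$ and $V(b)=\sum_{n\in\Z}|b(n+1)-b(n)|$. A function is \emph{$1$-bounded} if its modulus is at most $1$. An \emph{$H$-product} on $[N]$ is a function $a(n)b(n)$, where $a,b$ are $1$-bounded, $a$ has period $H$, and $b$ is supported on $[N]$ with
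\[
V(b)\le NH^{-4/5}.
\]
Let $\|F\|_H$ be the infimum of $\sum|c_i|$ over all ways of writing $F=\sum c_iF_i$ with $H$-products $F_i$. A $1$-bounded matrix of rank $r$ has $\|F\|_H\ll r$ (Lemma \ref{rank}).

\begin{theorem}\label{main}
Fix $C>0$.
\begin{enumerate}
\item[(i)] Fix $q\ge2$ and $\varepsilon>0$. As $N\to\infty$,
\[
\sum_{n\le N}\ff(n)F(n)=o(N),
\]
uniformly over all $H$ dividing a power of $q$ with $\exp((\log N)^{4/5})\le H\le N^{1-\varepsilon}$, and all $1$-bounded $F$ with $\|F\|_H\le(\log N)^C$.
\item[(ii)] With no arithmetic condition on $H$,
\[
\lim_{H\to\infty}\ \limsup_{N\to\infty}\ \sup_F\ \frac1N\Bigl|\sum_{n\le N}\ff(n)F(n)\Bigr|=0,
\]
where $F$ ranges over the $1$-bounded functions on $[N]$ with $\|F\|_H\le(\log H)^C$.
\end{enumerate}
\end{theorem}

In particular, $\ff a$ cancels in almost all intervals of length $H^{4/5}$, for an arbitrary $1$-bounded $a$ of period $H$. For $a=1$ this is a case of the Matom\"aki--Radziwi\l\l\ theorem \cite{MRa}. For intervals much longer than the period one can split into residue classes, which is the setting of Klurman, Mangerel and Ter\"av\"ainen \cite{KMT}. Our intervals contain at most one element of each class, so that splitting gives nothing.

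Each part of the theorem has an application to one of the two lines above. The definitions are recalled in Section 2.

\begin{cor}\label{comm}
Fix $q\ge2$ and $\varepsilon,C>0$, and let $\varepsilon\nu\le\kappa\le(1-\varepsilon)\nu$. Alice knows the lowest $\kappa$ base $q$ digits of $n<q^\nu$, and Bob knows all but the lowest $\lceil4\kappa/5\rceil$. Let $F(n)$ be the expected output of a randomized protocol with at most $C\log\nu$ bits of communication and outputs in the unit disc. Then, uniformly,
\[
\sum_{n<q^\nu}\ff(n)F(n)=o(q^\nu).
\]
The same holds if $F$ is $1$-bounded and computed by an ordered branching program of width at most $\nu^C$.
\end{cor}

So no such protocol predicts $\lambda(n)$ for a proportion of inputs exceeding $1/2+o(1)$.

\begin{cor}\label{sadic}
Let $(\mathbb X,\sigma)$ be an $S$-adic subshift of constant length whose alphabets satisfy $\liminf_j|\mathcal A_j|<\infty$. For every continuous function $\varphi$ on $\mathbb X$, uniformly in $\mathbf x\in\mathbb X$,
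\[
\frac1N\sum_{n\le N}\mu(n)\varphi(\sigma^n\mathbf x)\longrightarrow0.
\]
\end{cor}

The substitutions and their lengths are arbitrary here. With logarithmic averages, part (ii) of Theorem \ref{main} follows from Tao's two-point theorem \cite{Tao}. As stated, it would also follow from Chowla's two-point conjecture for fixed pairs of linear forms and ordinary averages. Our proof uses neither. Part (i) concerns shifts and moduli as large as a power of $N$, which statements about fixed linear forms do not reach.

We obtain no explicit rate, and no analogue for the primes. A function of period $r$ has rank at most $r$, so a substantially larger rank in (i) would have to confront exceptional characters beyond the Siegel--Walfisz range.

One step of our argument resembles the treatment of twisted correlations by Marshall-Maldonado \cite{MM}. There the integers are sorted by the digits that absorb the carries of an addition, and the remaining digits are summed out as a product. Related uses of carries appear in \cite{Bes,MR15}. Our carries come from multiplication by primes. Summing out the high digits leaves a correlation of the low digits, twisted by a slowly varying function of the carry. We know nothing else about this twist. However, it remains slowly varying when the relation is iterated along a chain of primes, and one difference then removes it. What is left is a function of a ratio modulo $H$, which forces a Dirichlet character to appear.

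Several ingredients are borrowed. The introduction of a prime factor is the argument of Daboussi and K\'atai \cite{Kat,BSZ}. Chains of primes are used in \cite{MRT20} to study local frequencies. Replacing a test function by a dual function is a device from additive combinatorics, as in \cite{PP}. The estimates of Section 4 follow \cite{MRa,MRT15}.

Section 2 collects definitions and the results we quote. Section 3 proves the inverse theorem. Section 4 shows that its conclusion fails for sums built from $\ff$, and Section 5 deduces the statements above. The Appendix contains the Dirichlet polynomial estimate used in Section 4.

\section{Background}

We write $e(x)=e^{2\pi ix}$, and $\E$ denotes a uniform average over a finite set. Functions of period $H$ are identified with functions on $\Z/H\Z$. Quotients of residue classes are taken in the group of units.

\subsection{Rank, protocols and branching programs}

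\begin{lemma}\label{rank}
Let $H\le N$ and let $a,b$ be $1$-bounded. Suppose $a$ has period $H$, and $b$ is constant on each interval of a partition of $\Z$ into intervals of length at least $H^{4/5}$. Then $\|ab\|_H\ll1$ on $[N]$. If the matrix $F(x+Hy)$ is $1$-bounded and has rank $r$, then $\|F\|_H\ll r$.
\end{lemma}

\begin{proof}
The first claim holds because $V(b\one_{[N]})\ll NH^{-4/5}$. For the second, choose an $r\times r$ minor of largest modulus. By Cramer's rule, every column is a combination of the $r$ chosen columns with coefficients of modulus at most $1$. Thus $F(x+Hy)=\sum_{i\le r}a_i(x)b_i(y)$ with $1$-bounded factors.
\end{proof}

In a deterministic protocol, two players exchange bits, each depending on the sender's input and on the earlier bits. The output is determined by the transcript. The indicator of the inputs with a given transcript is a function of Alice's input times a function of Bob's input \cite{KN}. A randomized protocol is a probability distribution on deterministic ones.

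An \emph{ordered branching program} of width $W$ reads the digits once, in increasing or decreasing order of significance. It has at most $W$ states, its transitions may depend on the position, and its output is a function of the final state. Sending the state at a cut and then the final state gives a protocol with $O(\log W)$ bits.

\subsection{$S$-adic subshifts of constant length}
Let $\mathcal A_j$, $j\ge0$, be finite alphabets, and let $\zeta_j:\mathcal A_{j+1}\to\mathcal A_j^{\ell_j}$ be substitutions with $\ell_j\ge2$. The words $\zeta_0\cdots\zeta_{j-1}(c)$, $c\in\mathcal A_j$, are the \emph{words of level $j$}. They have length $H_j=\ell_0\cdots\ell_{j-1}$. The subshift $\mathbb X\subset\mathcal A_0^\Z$ consists of the sequences in which every finite subword occurs in a word of some level. The shift is denoted by $\sigma$.

\begin{example}
Take $\mathcal A_j=\{0,1\}$, let $\zeta_j(0)$ be any word starting with $0$, and let $\zeta_j(1)$ be its complement. This gives Keane's generalized Morse subshifts \cite{Kea}. The choice $\zeta_j(0)=01$ gives the Thue--Morse subshift.
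\end{example}

\subsection{Characters and Dirichlet polynomials}
We use the Tur\'an--Kubilius inequality, Siegel's theorem, and the Siegel--Walfisz theorem for $\ff$; see \cite{IK}. We also use the mean value theorem
\begin{equation}\label{mvt}
\int_{-T}^T\Bigl|\sum_{m\le Y}c_mm^{it}\Bigr|^2dt\ll(T+Y)Y\qquad(|c_m|\le1).
\end{equation}
Let $\mathcal X$ be a set of characters modulo $r\ge3$, and let $u$ be supported on an interval of $h$ integers. Then
\begin{equation}\label{HM}
\sum_{\chi\in\mathcal X}\Bigl|\sum_nu(n)\chi(n)\Bigr|^2\le\bigl(h+C_0|\mathcal X|\sqrt r\log r\bigr)\sum_n|u(n)|^2,
\end{equation}
with $C_0$ absolute. This is the Hal\'asz--Montgomery method \cite{Mon}. The norm of the Gram matrix of the characters on the interval is at most its largest absolute row sum, and P\'olya--Vinogradov bounds the off-diagonal entries.

\begin{theorem}[\cite{Iwa}]\label{iwaniec}
There is an absolute $c>0$ with the following property. Let $r\ge3$, let $\operatorname{rad}r$ be the product of the primes dividing $r$, and put $l=\log(r(|\operatorname{Im}s|+3))$. Then $\prod_{\chi\bmod r}L(s,\chi)$ has at most one zero in
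\[
\operatorname{Re}s>1-\frac{c}{\log\operatorname{rad}r+(l\log2l)^{3/4}}.
\]
Such a zero is real and belongs to a real character.
\end{theorem}

\subsection{Multiplicative functions in short intervals}
The next statement is \cite[Lemma 2.2 and Theorem 2.3]{MRT15}, applied to $\ff\chi$ with $W=(\log h)^R$.

\begin{theorem}[\cite{MRT15}]\label{mrt}
Let $R\ge5$ and let $h$ be large in terms of $R$. For all large $Y$ there is a set $\cS\subset[1,Y]$, depending only on $R,h,Y$, which omits $O_R(Y\log\log h/\log h)$ of the positive integers up to $Y$ and has the following property. If $\chi$ is a Dirichlet character and $Y$ is large in terms of $R,h,\chi$, then
\[
\sup_{\alpha\in\R}\int_\R\Bigl|\sum_{x\le m\le x+h}\one_\cS(m)\ff(m)\chi(m)e(\alpha m)\Bigr|\,dx\ll hY(\log h)^{1-R/4}.
\]
\end{theorem}

\section{Results}

Fix an integer $k\ge1$ and a real $A>0$. In this section $H$ is large in terms of $k$ and $A$, and implied constants may depend on them. Let $P,X$ satisfy
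\begin{equation}\label{parameters}
H^{0.76}\le(2P)^k\le H^{0.78},\qquad X\ge PH,
\end{equation}
and put $L=\lceil2(2P)^k\rceil$. Let $\cP$ be a set of primes in $(P,2P]$ not dividing $H$, so that $|\cP|\le P$. Let $g$ be a $1$-bounded function supported on the positive integers coprime to $H$. Define
\begin{equation}\label{deff}
f(v)=\sum_{p\in\cP,\ pm=v}g(m)\qquad(1\le v\le X),
\end{equation}
and $f(v)=0$ otherwise. For $1\le z<P$, counting the multiples of each $p$ gives
\begin{equation}\label{fbound}
\E_{j\in[L]}|f(n+jz)|\le|\cP|\Bigl(\frac1P+\frac1L\Bigr)\le2.
\end{equation}

For $z\ge1$, let $z_1$ be the largest divisor of $z$ composed of primes dividing $H$. Put $H_z=z_1H$, and for a character $\chi$ modulo $H_z$ set
\[
\Sigma(z,\chi)=\sum_{n\in\Z}\bigl|\E_{j\in[L]}f(n+jz)\chi(n+jz)\bigr|.
\]
The aim of this section is the following inverse theorem.

\begin{theorem}\label{inverse}
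Let $a_0,b$ be $1$-bounded. Suppose $a_0$ has period $H$, and $b$ is supported on $[1,X]$ with $V(b)\le XH^{-0.79}$. If
\[
\Bigl|\sum_vf(v)a_0(v)b(v)\Bigr|\ge X(\log H)^{-A},
\]
then there are a positive integer $z\le(\log H)^{25kA}$ and a character $\chi$ modulo $H_z$ such that
\[
\Sigma(z,\chi)\ge X(\log H)^{-25kA}.
\]
\end{theorem}

In the next three subsections, $b$ is as in the theorem, and $a$ is any $1$-bounded function on $\Z/H\Z$ which vanishes off the units and satisfies
\begin{equation}\label{hyp}
\Bigl|\sum_vf(v)a(v)b(v)\Bigr|\ge\delta X,\qquad\delta\ge(\log H)^{-3A}.
\end{equation}
Any negative power of $H$ is therefore negligible compared with a fixed power of $\delta$.

\subsection{Correlations twisted by a carry}
To see the mechanism, suppose $b$ depends only on $\lfloor n/H\rfloor$. For $n=x+Hy$ with $0\le x<H$,
\[
pn=(px\bmod H)+H\bigl(py+\lfloor px/H\rfloor\bigr).
\]
Hence $b(pn)$ depends on $x$ only through the carry $\lfloor px/H\rfloor$, which seldom changes when $x$ increases by $1$. The next lemma records this for general $b$. We give $\Z/H\Z$ the inner product $\langle u,u'\rangle=\E_xu(x)\overline{u'(x)}$.

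\begin{lemma}\label{operator}
There are $1$-bounded functions $c_{p,p'}$ on $\Z/H\Z$ with
\begin{equation}\label{slow}
\E_x|c_{p,p'}(x+1)-c_{p,p'}(x)|\le2PH^{-0.79},
\end{equation}
such that the operator
\[
Tu(x)=P^{-2}\sum_{p,p'\in\cP}c_{p,p'}(x/p)\,u(p'x/p)
\]
is positive semidefinite and $\langle Ta,a\rangle\ge\delta^2/4$.
\end{lemma}

\begin{proof}
Put $X_1=H\lceil X/(PH)\rceil$, so that $X/P\le X_1\le2X/P$. The function $\beta(n)=\overline{b(pn)}\,b(p'n)$ is supported on $[X_1]$, and $V(\beta)\le2V(b)$. Define
\[
c_{p,p'}(x)=\frac H{X_1}\sum_{n\equiv x\ (H)}\beta(n).
\]
This function is $1$-bounded. The left side of \eqref{slow} is at most $V(\beta)/X_1\le2PH^{-0.79}$. Replacing $x$ by $px$ gives
\[
\langle Tu,u\rangle=P^{-2}\sum_{p,p'}\E_x\,c_{p,p'}(x)\overline{u(px)}u(p'x)
=\E_{n\in[X_1]}\Bigl|\frac1P\sum_pu(pn)b(pn)\Bigr|^2.
\]
So $T$ is positive semidefinite. Finally, \eqref{hyp} and Cauchy--Schwarz give
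\[
\delta^2X^2\le\Bigl|\sum_{n\le X_1}g(n)\sum_pa(pn)b(pn)\Bigr|^2\le X_1^2P^2\langle Ta,a\rangle\le4X^2\langle Ta,a\rangle.\qedhere
\]
\end{proof}

\subsection{Removal of the twist}
We now iterate $T$, to obtain dilations of size about $L$, and then take a difference. Let $\tau(m)=\max(L-|m|,0)/L^2$. This is the law of $j-j'$ for independent uniform $j,j'\in[L]$.

\begin{lemma}\label{difference}
There is a positive integer $z\ll\delta^{-4k}$ such that the function
\[
\Gamma(w)=\sum_{m\in\Z}\tau(m)\,a(m(w+z))\,\overline{a(mw)}
\]
satisfies $\E_{w\bmod H}|\Gamma(w)|^2\gg\delta^{4k}$.
\end{lemma}

\begin{proof}
Since $T$ is positive semidefinite and $\langle a,a\rangle\le1$, the spectral theorem and Jensen's inequality give $\langle T^ka,a\rangle\ge(\delta^2/4)^k$. Expand $T^k$, write $m=p_1\cdots p_k$ and $m'=p_1'\cdots p_k'$, and substitute $x=mw$. We obtain
\begin{equation}\label{power}
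\delta^{2k}\ll P^{-2k}\sum_{p_i,p_i'\in\cP}\bigl|\E_w\,C(w)\phi_{m,m'}(w)\bigr|,
\end{equation}
where
\[
\phi_{m,m'}(w)=\overline{a(mw)}\,a(m'w),\qquad C(w)=\prod_{i=1}^kc_{p_i,p_i'}(r_iw),
\]
and $r_i=p_1'\cdots p_{i-1}'p_{i+1}\cdots p_k$. Each $r_i$ is a unit modulo $H$ and is at most $(2P)^{k-1}$. By \eqref{slow} and \eqref{parameters}, for $s\ge1$,
\[
\E_w|C(w+s)-C(w)|\le ks(2P)^kH^{-0.79}\le ksH^{-0.01}.
\]

Let $Z=\lceil C_1\delta^{-4k}\rceil$, with a large constant $C_1$ chosen below. Shifting $w$ by $s\in[Z]$ gives
\[
\bigl|\E_wC(w)\phi_{m,m'}(w)\bigr|\le\E_w\bigl|\E_{s\in[Z]}\phi_{m,m'}(w+s)\bigr|+kZH^{-0.01}.
\]
The last term is negligible. The sum in \eqref{power} has at most $P^{2k}$ terms, so Cauchy--Schwarz gives
\[
\delta^{4k}\ll P^{-2k}\sum_{p_i,p_i'}\E_w\bigl|\E_{s\in[Z]}\phi_{m,m'}(w+s)\bigr|^2.
\]
The implied constant does not depend on $C_1$.

Each value of $m$ arises at most $k!$ times and lies in $[1,L/2]$, where $\tau(m)\ge1/(2L)\gg P^{-k}$. The same holds for $m'$. By positivity we may extend the sum to all integers $m,m'$:
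\begin{align*}
\delta^{4k}&\ll\sum_{m,m'\in\Z}\tau(m)\tau(m')\,\E_w\bigl|\E_{s\in[Z]}\phi_{m,m'}(w+s)\bigr|^2\\
&=\E_{s,s'\in[Z]}\E_w\Bigl|\sum_m\tau(m)\,a(m(w+s))\,\overline{a(m(w+s'))}\Bigr|^2.
\end{align*}
The terms $s=s'$ contribute at most $1/Z$, and can be discarded if $C_1$ is large. Some pair $s\ne s'$ therefore contributes $\gg\delta^{4k}$. Take $z=|s-s'|$ and translate $w$.
\end{proof}

\subsection{Appearance of a character}
The two arguments of $a$ in $\Gamma(w)$ have ratio $1+z/w$, whatever the value of $m$. This allows us to pass to multiplicative characters. For the integer $z$ of Lemma \ref{difference} and $\chi$ modulo $H_z$, put
\[
B(\chi)=\E_{y\bmod H_z}\bigl|\E_{j\in[L]}a(y+jz)\chi(y+jz)\bigr|^2.
\]

\begin{lemma}\label{character}
There is a character $\chi$ modulo $H_z$ with $B(\chi)\gg\delta^{12k}$.
\end{lemma}

\begin{proof}
The moduli $H$ and $H_z$ have the same prime divisors. If $w$ is a unit modulo $H$, the class $1+zw^{-1}$ is well defined modulo $H_z$, because $z_1\mid z$. This class determines $w$, because $z/z_1$ is a unit modulo $H$. Define a $1$-bounded function on $\Z/H_z\Z$ by
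\[
G(1+zw^{-1})=\overline{\Gamma(w)}\qquad(w\text{ a unit modulo }H),
\]
and $G=0$ at all other classes. We claim that
\begin{equation}\label{ratio}
\E_w|\Gamma(w)|^2=\sum_m\tau(m)\,\E_{y\bmod H_z}\,a(y+mz)\,\overline{a(y)}\,G\Bigl(\frac{y+mz}y\Bigr),
\end{equation}
where terms with $y$ not a unit are zero.

To check this, expand the factor $\Gamma(w)$ in $\Gamma(w)\overline{\Gamma(w)}$. If $m$ is a unit modulo $H$, substitute $y\equiv mw\pmod H$. If $m$ is not a unit, its term on the left vanishes because $a(mw)=0$. Its term on the right also vanishes, since $zm/y\equiv zw^{-1}\pmod{H_z}$ would force $m/y\equiv w^{-1}\pmod H$.

On the units modulo $H_z$, write $G=\sum_\chi\widehat G(\chi)\chi$, so that $\sum|\widehat G(\chi)|^2\le1$. By the definition of $\tau$, the right side of \eqref{ratio} equals $\sum_\chi\widehat G(\chi)B(\chi)$. Lemma \ref{difference} and Cauchy--Schwarz now give
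\begin{equation}\label{lower}
\sum_\chi B(\chi)^2\gg\delta^{8k}.
\end{equation}

We bound this sum from above. Put $\theta=C_0\sqrt{H_z}\log H_z/L$. Apply \eqref{HM} on the interval $(y,y+Lz]$ and average over $y$. For every set $\mathcal X$ of characters,
\[
\sum_{\chi\in\mathcal X}B(\chi)\le z+|\mathcal X|\theta.
\]
For $\mathcal X=\{\chi:B(\chi)\ge2\theta\}$ this implies $\sum_{\mathcal X}B(\chi)\le2z$. Since $Lz<H$, orthogonality gives $\sum_\chi B(\chi)\le H_z/L$. Hence
\[
\sum_\chi B(\chi)^2\le2z\max_\chi B(\chi)+\frac{2\theta H_z}L.
\]
As $L\ge H^{0.76}$, the last term is $\ll z^{3/2}H^{-0.02}\log H$, which is negligible. Comparison with \eqref{lower} gives $\max B(\chi)\gg\delta^{8k}/z\gg\delta^{12k}$.
\end{proof}

\subsection{Passage to the dual function}
So far the character is attached to $a$. A suitable choice of $a$ transfers it to $f$.

\begin{proof}[Proof of Theorem \ref{inverse}]
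Put $\delta_0=(\log H)^{-A}$ and
\[
a_1(x)=\frac HX\sum_{v\equiv x\ (H)}f(v)b(v).
\]
This function vanishes off the units. Each $p\in\cP$ has at most $X/(pH)+1$ multiples up to $X$ in a given class modulo $H$. Since $X\ge PH$, we get $|a_1|\le2$.

The hypothesis says that $|\E_xa_0(x)a_1(x)|\ge\delta_0$, so $\E_x|a_1(x)|^2\ge\delta_0^2$. Thus $a=\overline{a_1}/2$ satisfies \eqref{hyp} with $\delta=\delta_0^2/2$. Apply Lemmas \ref{difference} and \ref{character}, and conjugate the character. The inner averages defining $B$ are bounded by $1$, so we obtain $z\ll\delta_0^{-8k}$ and $\chi$ modulo $H_z$ with
\begin{equation}\label{dual}
\E_{y\bmod H_z}\bigl|\E_{j\in[L]}a_1(y+jz)\chi(y+jz)\bigr|\gg\delta_0^{24k}.
\end{equation}
The inner average equals
\[
\frac HX\sum_{n\equiv y\ (H)}\E_{j\in[L]}(fb)(n+jz)\,\chi(y+jz).
\]
Fix $n$ and write $y=n+Hs$. Only those $j$ for which $n+jz$ is a unit contribute. For them,
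\[
\chi(y+jz)=\chi(n+jz)\,\chi\bigl(1+Hs(n+jz)^{-1}\bigr).
\]
The last factor depends only on $n+jz$ modulo $z_1$, so it is independent of $j$. The triangle inequality in \eqref{dual} therefore gives
\[
\sum_{n\in\Z}\bigl|\E_{j\in[L]}(fb\chi)(n+jz)\bigr|\gg\delta_0^{24k}X.
\]
Replace $b(n+jz)$ by $b(n)$. By \eqref{fbound}, the total error is at most $2LzV(b)\ll zH^{-0.01}X$, which is negligible. Since $|b(n)|\le1$, we conclude that $\Sigma(z,\chi)\gg\delta_0^{24k}X$. For large $H$ this proves both stated bounds.
\end{proof}

\section{The M\"obius function in short progressions}

We keep the notation of Section 3, and assume in addition that $P\le H^{0.01}$. Fix $B>0$. Let $z\le(\log H)^B$, and let $\chi$ be a character modulo $H_z$. The two propositions below bound $\Sigma(z,\chi)$ in the two ranges of Theorem \ref{main}.

\subsection{Large periods}

\begin{prop}\label{large}
Suppose that $H$ divides a power of $q$ and that $H\ge\exp((\log X)^{4/5})$. Let $\cP$ consist of all primes not dividing $H$ in an interval $I\subset(P,2P]$, and let $g(m)=\ff(m)\one_{(m,H)=1}$. Then, for every $A'>0$,
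\[
\Sigma(z,\chi)\ll_{q,k,B,A'}X(\log X)^{-A'}.
\]
\end{prop}

The proof is given in the Appendix.

\subsection{Fixed periods}

\begin{prop}\label{fixed}
Fix $R\ge5$. Let $\cS$ be the set of Theorem \ref{mrt} for $h=\lfloor H^{1/2}\rfloor$ and $Y=X/P$, and let $g(m)=\ff(m)\one_\cS(m)\one_{(m,H)=1}$. If $H$ is large in terms of $k,B,R$, and $X$ is large in terms of these and $H$, then
\[
\Sigma(z,\chi)\ll_RX(\log H)^{B+1-R/4}.
\]
\end{prop}

\begin{proof}
By \eqref{fbound}, the integers $n$ outside $[0,X-Lz]$ contribute $O(Lz)$. For the other $n$, the average in $\Sigma(z,\chi)$ equals
\[
\frac1L\sum_{p\in\cP}\chi(p)\sum_{\substack{n/p<m\le(n+Lz)/p\\ pm\equiv n\ (z)}}\one_\cS(m)\ff(m)\chi(m).
\]
As $p>z$, the congruence selects one class of $m$ modulo $z$. Detect it by averaging over the additive characters $e(\alpha m)$, $\alpha\in\{0,1/z,\dots,(z-1)/z\}$. For a $1$-bounded sequence $u$ and real numbers $s<t$,
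\[
\Bigl|\sum_{s<m\le t}u(m)\Bigr|\le\frac1h\int_s^t\Bigl|\sum_{x\le m\le x+h}u(m)\Bigr|\,dx+O(h).
\]
For fixed $p$, each $x$ belongs to at most $Lz+1$ of the intervals $[n/p,(n+Lz)/p]$. For fixed $H$ there are finitely many possible $\chi$, so Theorem \ref{mrt} applies to all of them once $X$ is large. Summing over $n$ and $p$ gives
\[
\Sigma(z,\chi)\ll\frac PL\Bigl(Lz\,\frac XP(\log h)^{1-R/4}+hX\Bigr)+Lz.
\]
Since $Ph/L\le H^{-1/4}$, the proposition follows.
\end{proof}

\section{Orthogonality to functions of low rank}

\begin{proof}[Proof of Theorem \ref{main}]
We treat both parts together. We may assume $\varepsilon<1$, and in part (ii) we take $\varepsilon=1/2$. In both cases $N\ge H^{1+\varepsilon}$ and $\|F\|_H\le(\log H)^{2C}$. Below, $o(1)$ refers to $H\to\infty$, and in part (ii) $N$ is always large in terms of $H$. Extend $F$ by zero outside $[N]$.

Fix a small $0<\gamma<\varepsilon/100$. Let $\mathcal Q$ be the set of primes in $(H^\gamma,H^{\varepsilon/100}]$ not dividing $H$. Then
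\[
\cL:=\sum_{p\in\mathcal Q}\frac1p=\log\frac{\varepsilon}{100\gamma}+o(1),
\]
and we may assume $\cL\ge1$. By Tur\'an--Kubilius,
\[
\sum_{n\le N}\bigl|\#\{p\in\mathcal Q:p\mid n\}-\cL\bigr|\ll N\cL^{1/2}.
\]
Since $\ff(pm)=-\ff(m)$ when $p\nmid m$, and $|F|\le1$, it follows that
\begin{equation}\label{TK}
\sum_{n\le N}\ff(n)F(n)=-\frac1\cL\sum_{p\in\mathcal Q}\sum_m\ff(m)F(pm)+O(N\cL^{-1/2})+o(N).
\end{equation}

Let $d(m)$ be the largest divisor of $m$ composed of primes dividing $H$. We have
\[
\sum_{m\le Y}\log d(m)\le Y\sum_{p\mid H}\frac{\log p}{p-1}\ll Y\log\log(3H).
\]
Hence the terms of \eqref{TK} with $d(m)>H^{\varepsilon/100}$ contribute $o(N)$. Sort the other terms by $d=d(m)$, and split $\mathcal Q$ into $O(\log H)$ sets $\cP=\mathcal Q\cap(P,2P]$, with $H^\gamma\le P\le H^{\varepsilon/100}$. Up to $o(N)$, the main term of \eqref{TK} is
\begin{equation}\label{pieces}
-\frac1\cL\sum_{d,P}\ff(d)\sum_{p\in\cP}\sum_mg(m)F(dpm),\qquad g(m)=\ff(m)\one_{(m,H)=1}.
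\end{equation}
Note that $\sum_d1/d\le\prod_{p\mid H}(1-1/p)^{-1}\ll\log\log(3H)$.

For each pair $(d,P)$, put $X=N/d$. Then $X\ge PH$. Since $2P\le H^{0.02}$, there is an integer $1\le k\le1/\gamma$ for which \eqref{parameters} holds. Set
\[
A=2C+3,\qquad B=25A/\gamma,\qquad R=8B+8.
\]
In part (ii), we replace $g$ in each term of \eqref{pieces} by the function of Proposition \ref{fixed}. This removes $O_R((X/P)\log\log H/\log H)$ values of $m$ for each $p\in\cP$. As $|F|\le1$, the total change is $O_R(N(\log\log H)^2/\log H)=o(N)$.

Proposition \ref{large} in part (i), and Proposition \ref{fixed} in part (ii), now give
\begin{equation}\label{small}
\Sigma(z,\chi)<X(\log H)^{-B}
\end{equation}
for every $z\le(\log H)^B$ and every $\chi$ modulo $H_z$.

Let $ab$ be an $H$-product on $[N]$. The function $v\mapsto a(dv)$ has period $H$. The function $v\mapsto b(dv)$ is supported on $[1,X]$, and its variation is at most $NH^{-4/5}\le XH^{-0.79}$. Since $25kA\le B$, Theorem \ref{inverse} and \eqref{small} imply
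\[
\Bigl|\sum_{p\in\cP}\sum_mg(m)a(dpm)b(dpm)\Bigr|<\frac Nd(\log H)^{-A}.
\]
Expanding $F$ into $H$-products, we find that \eqref{pieces} is
\[
\ll N(\log H)^{2C+1-A}\log\log H=o(N).
\]
Thus the left side of \eqref{TK} is $O(N\cL^{-1/2})+o(N)$, with an absolute constant in the first term. Letting $\gamma\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix}]
Let $M$ be the matrix in the statement. Then
\begin{align*}
\|M\|^4\le\operatorname{tr}\bigl((MM^{t})^2\bigr)&=\sum_{x,x'}\Bigl(\sum_yM(x,y)M(x',y)\Bigr)^2\\
&=\sum_{x',y'}M(x',y')\sum_{x,y}M(x,y)\,M(x,y')M(x',y).
\end{align*}
For fixed $x',y'$, the matrix $M(x,y')M(x',y)$ is $1$-bounded and has rank at most one. By Lemma \ref{rank} and Theorem \ref{main}(i), the last inner sum is $o(N)$ uniformly. The whole expression is therefore $o(N^2)$, which gives both assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{comm}]
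By averaging, it suffices to treat deterministic protocols. Take $H=q^\kappa$ and $N=q^\nu$. The indicator of each transcript has the form
\[
a(n\bmod H)\,b\bigl(\lfloor n/q^{\lceil4\kappa/5\rceil}\rfloor\bigr).
\]
There are $\nu^{O(1)}$ transcripts, so Lemma \ref{rank} gives $\|F\|_H\le\nu^{O(1)}$. Apply Theorem \ref{main}(i). Branching programs are a special case by Section 2.1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sadic}]
By uniform approximation, we may assume that $\varphi$ is $1$-bounded and depends only on the coordinates in $[-r,r]$. Choose $W$ such that $|\mathcal A_j|\le W$ for infinitely many $j$. Take such a $j$ and put $H=H_j$.

For $N>H$, the word $\mathbf x_{[1-r,N+r]}$ lies in a word of level greater than $j$. So it is covered by consecutive words of level $j$. Put $F(n)=\varphi(\sigma^n\mathbf x)$ if $[n-r,n+r]$ lies within one of these words, and $F(n)=0$ otherwise. This changes $O(rN/H)$ terms of the sum.

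We have $F=\sum_{c\in\mathcal A_j}a_cb_c$, where $a_c$ has period $H$ and $b_c$ indicates that $n$ lies in a word of type $c$. Lemma \ref{rank} gives $\|F\|_H\ll W$. Let $N\to\infty$ and then $j\to\infty$, and apply Theorem \ref{main}(ii).
\end{proof}

\section{Appendix}

We prove Proposition \ref{large}. Write $\ell=\log X$. Its hypotheses give $\ell^{4/5}\ll\log P\le\ell$. Implied constants may depend on $q,k,B$ and on the exponents of $\ell$.

\subsection{A preliminary lemma}

\begin{lemma}\label{primes}
Let $\psi$ be a character of modulus $3\le r\le X$, with $\operatorname{rad}r\le q\ell^B$. For $|t|\le X$ and every $A_2>0$,
\[
\sum_{p\in I}\psi(p)p^{it}\ll P\ell^{-A_2}+\one_{\psi\text{ principal}}\,\frac P{1+|t|}.
\]
\end{lemma}

\begin{proof}
A real character modulo $r$ has conductor at most $4\operatorname{rad}r$. By Siegel's theorem, its real zeros are at distance $\gg\ell^{-1/2}$ from $1$. Together with Theorem \ref{iwaniec}, this shows that for large $X$ the function $L(s,\psi)$ has no zero with
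\[
\operatorname{Re}s\ge1-\ell^{-0.77},\qquad|\operatorname{Im}s|\le3X.
\]
There are $O(\ell)$ zeros in each unit range of heights. The partial fraction formula thus bounds $L'/L$, minus its polar part, by $O(\ell^2)$ when $1-\frac12\ell^{-0.77}\le\operatorname{Re}s\le2$ and $|\operatorname{Im}s|\le2X$.

For $P\le x\le2P$, apply Perron's formula to $-\frac{L'}L(s-it,\psi)$. Truncate at a height $T_0\asymp\ell^{A_2+3}$ with $|T_0-|t||\ge1$, and move the contour to $\operatorname{Re}s=1-\frac12\ell^{-0.77}$. The truncation and the horizontal segments contribute $O(x\ell^2/T_0)$. The vertical segment contributes $O(x\ell^3\exp(-c\ell^{0.03}))$ for some $c>0$. Hence
\[
\sum_{n\le x}\Lambda(n)\psi(n)n^{it}=\one_{\psi\text{ principal},\ |t|<T_0}\,\frac{x^{1+it}}{1+it}+O(x\ell^{-A_2}).
\]
Remove the higher prime powers and apply partial summation.
\end{proof}

\subsection{Upper bounds in short progressions}

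\begin{proof}[Proof of Proposition \ref{large}]
Put $h=Lz$ and $\eta=\ell^{-A_1}$, where $A_1$ is a large constant. For a class $c$ modulo $z$, define
\[
u(v)=\one_{v\equiv c\ (z)}\,\chi(v)\sum_{\substack{p\in I,\ m\le X/P\\ pm=v}}\ff(m).
\]
Then $|u(v)|\ll\ell$. For $v\le X$ in the class $c$, we have $u(v)=f(v)\chi(v)$. By \eqref{fbound}, the integers $n$ outside $[\eta X,X-h]$ contribute $O(\eta X)$ to $\Sigma(z,\chi)$. It is enough to prove, for each $c$, that
\begin{equation}\label{goal}
\sum_{\eta X\le n\le X-h}\Bigl|\frac1h\sum_{n<v\le n+h}u(v)\Bigr|\ll\eta\ell X,
\end{equation}
for then $\Sigma(z,\chi)\ll z^2\eta\ell X$.

Let $\rho=\eta h/X$ and $U(x)=\sum_{x<v\le xe^\rho}u(v)$. In the integral $\int_n^{n+h}U(x)\,dx/x$, the coefficient of $u(v)$ lies in $[0,\rho]$. It equals $\rho\one_{n<v\le n+h}$, except for $O(\eta h)$ values of $v$ near the endpoints. Thus the left side of \eqref{goal} is
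\[
\ll\frac1\rho\int_{\eta X}^X|U(x)|\frac{dx}x+\eta\ell X.
\]
By Cauchy--Schwarz and Plancherel's theorem in the variable $\log x$, the first term is $\ll(\ell\mathcal I)^{1/2}$, where
\[
\mathcal I=\int_\R\Bigl|\sum_vu(v)v^{it}\Bigr|^2\omega(t)\,dt,\qquad\omega(t)=\min\bigl(1,(\rho t)^{-2}\bigr).
\]
It remains to show that $\mathcal I\ll X^2\ell^{-A_3}$ for every $A_3$.

The primes in $I$ exceed $z$, so $\sum_vu(v)v^{it}=\sum_sD_s(t)E_s(t)$. Here $s$ runs over the units modulo $z$, and
\[
D_s(t)=\sum_{\substack{p\in I\\ p\equiv s\ (z)}}\chi(p)p^{it},\qquad
E_s(t)=\sum_{\substack{m\le X/P\\ sm\equiv c\ (z)}}\ff(m)\chi(m)m^{it}.
\]
There are at most $\ell^B$ values of $s$, so we may treat each one separately. We have $\eta h\ge P$, and hence $1/\rho\le X/P$. Applying \eqref{mvt} on dyadic ranges gives
\begin{equation}\label{means}
\int_\R|E_s|^2\omega\,dt\ll\frac{X^2}{P^2},\qquad\int_{|t|>X}|E_s|^2\omega\,dt\ll\frac1{\rho^2P}.
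\end{equation}
Since $|D_s|\le P$, the range $|t|>X$ contributes $\ll X^2P/(\eta h)^2\ll X^2/H$, which is acceptable.

For $|t|\le X$, detect $p\equiv s$ by the characters $\psi$ modulo $z$. Each $\chi\psi$ is a character modulo $zH\le X$, and $\operatorname{rad}(zH)\le qz$. Lemma \ref{primes} gives $D_s(t)\ll P\ell^{-A_2}$, unless some $\chi\psi$ is principal and $|t|\le\ell^{A_2}$. Outside that case, \eqref{means} bounds the contribution by $O(X^2\ell^{-2A_2})$.

In the remaining case the conductor of $\chi$ divides $z$, so $\chi$ has period $qz$. Split $E_s$ into classes modulo $qz$. The Siegel--Walfisz theorem and partial summation give $E_s(t)\ll(X/P)\ell^{-2A_2}$ for $|t|\le\ell^{A_2}$. This range therefore contributes $O(X^2\ell^{-3A_2})$. Since $A_2$ is arbitrary, \eqref{goal} follows.
\end{proof}

\end{document}
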